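\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{question*}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\title[The first $L^2$-Betti number and property $\Gamma$]{The first $L^2$-Betti number of II$_1$ factors with property $\Gamma$}
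\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first $L^2$-Betti number of a II$_1$ factor $M$, in the sense of Connes and Shlyakhtenko, measures the non-inner derivations from $M$ into the operators affiliated with $M\ovt M^{\op}$. These derivations are not assumed to be continuous, and the number was recently shown to be infinite for free group factors. We prove that it is zero for every II$_1$ factor with property $\Gamma$. We also construct full factors with separable predual for which it is zero.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

Let $M$ be a II$_1$ factor and let $\U(M)$ be the algebra of operators affiliated with $M\ovt M^{\op}$. A derivation $\delta:M\to\U(M)$ is a linear map satisfying
\[
\delta(xy)=(x\otimes1)\delta(y)+(1\otimes y^{\op})\delta(x),\qquad x,y\in M.
\]
It is inner if there is $\xi\in\U(M)$ with $\delta(x)=(x\otimes 1-1\otimes x^{\op})\xi$ for all $x$. Connes and Shlyakhtenko defined $L^2$-Betti numbers for tracial $^*$-algebras, extending those of discrete groups (\cite{CS05}). Thom showed that the first of them, $\beta_1^{(2)}(M)$, is the dimension of the space of derivations modulo the inner ones (\cite{Th08}).

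The definition is purely algebraic, which makes it hard to evaluate on a complete algebra. The first Betti number vanishes when the centre is diffuse (\cite{CS05}), as do the higher ones (\cite{Th08}). For factors, most work has concerned derivations that are continuous from the norm topology to the measure topology. Thom proved that these are inner when $M$ has a Cartan subalgebra or is not prime. Alekseev and Kyed proved the same when $M$ has property $\Gamma$ or property (T) (\cite{AK15}). Popa and Vaes then removed all hypotheses on $M$, and pointed out that their argument leaves the algebraic invariant undecided (\cite{PV15}).

The two theories are now known to differ. Huang, Kudaybergenov, Sukochev and Yan proved that $\beta_1^{(2)}(M)=\infty$ whenever $M$ has a generating tuple of free entropy dimension greater than one, as the free group factors do (\cite{HKSY26}). They also showed that $0$ and $\infty$ are the only possible values for a II$_1$ factor with separable predual. It remains to decide which factors take which value, and the vanishing theorems for continuous derivations are no guide to this.

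Recall that $M$ has \emph{property $\Gamma$} if every finite subset of $M$ commutes, up to an arbitrarily small error in $\|\cdot\|_2$, with a unitary of trace zero. This property forces the free entropy dimension of generators to be at most one (\cite{Vo96}), so the non-vanishing theorem does not apply.

\begin{question*}
Does the first $L^2$-Betti number vanish for every II$_1$ factor with property $\Gamma$?
\end{question*}

Our main result answers this question.

\begin{theorem}\label{thm:A}
Let $M$ be a II$_1$ factor with property $\Gamma$. Then every derivation $M\to\U(M)$ is inner. Equivalently, $\beta_1^{(2)}(M)=0$.
\end{theorem}

The hyperfinite factor has property $\Gamma$, as does every McDuff factor. The point of Theorem~\ref{thm:A}, however, is that it needs no asymptotically central matrix algebras. It applies to factors whose central sequences all commute with each other, such as the crossed product of a free ergodic probability measure preserving action of $\mathbb F_2$ that is not strongly ergodic.

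One might now guess that $\beta_1^{(2)}$ simply detects property $\Gamma$. Our second result shows that it does not. A II$_1$ factor with separable predual is \emph{full} if it does not have property $\Gamma$.

\begin{theorem}\label{thm:B}
Every tracial von Neumann algebra with separable predual embeds into a full II$_1$ factor $M$ with separable predual such that $\beta_1^{(2)}(M)=0$.
\end{theorem}

The factors in Theorem~\ref{thm:B} are built by iterating amalgamated free products, in the manner of Chifan, Ioana and Kunnawalkam Elayavalli (\cite{CIKE23}). We do not decide the value of $\beta_1^{(2)}$ for full factors that have a Cartan subalgebra, are not prime, or have property (T). Nor do we treat the higher Betti numbers.

Theorem~\ref{thm:A} is derived from a structural statement that makes no mention of derivations. Outside a small corner, any number of elements can be written exactly in terms of a fixed number of elements, with hyperfinite coefficients.

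\begin{theorem}\label{thm:C}
Let $M$ be a II$_1$ factor with property $\Gamma$ and separable predual. There is a hyperfinite subfactor $R\subseteq M$ with the following property. For all $x_1,\dots,x_q\in M$ and $\eps>0$, there are $u_1,\dots,u_{72}\in M$, elements $a_{jl},b_{jl}\in R$, and a projection $p\in M$ with $\tau(p)\leq\eps$, such that
\[
x_j-\sum_{l=1}^{72}a_{jl}u_lb_{jl}\in pMp,\qquad j=1,\dots,q.
\]
\end{theorem}

What matters about the number $72$ is that it does not depend on $q$. Applied to the $n^2$ matrix entries of a single element $x$, this shows that a suitably normalised derivation sends $x$ to an operator of rank at most $72/n$.

The method comes from Evington's solution of the trace problem for uniform tracial completions of $\mathcal Z$-stable C$^*$-algebras (\cite{Ev24}). There, as here, the object to be controlled may be discontinuous, while property $\Gamma$ provides only $2$-norm approximations. Evington builds a Cauchy sequence from such approximations, keeps it inside a fixed norm-closed hereditary subalgebra, and applies dimension functions to the limit. We use a fixed hereditary subalgebra, the corner $pMp$, to collect the $2$-norm errors of a Cauchy sequence. What remains converges in operator norm to an exact identity, and the effect of the corner on a derivation is bounded by a rank estimate. That estimate, and its use together with the non-commutative Lusin theorem, go back to \cite{Th08}.

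The new difficulty is to produce the Cauchy sequence. Each correction to our formula interacts with all the earlier ones, and the resulting cross terms are far larger than the error being corrected. In Lemma~\ref{lem:block} we show that, after an arbitrarily small perturbation, a sum of three commutators can be changed by any small element of a certain linear subspace. This uses only commuting central projections. In Lemma~\ref{lem:config} we combine six such sums so that all the cross terms fall into these subspaces and can be cancelled. The preparatory perturbation itself causes an error, so we run two copies of the construction and let each repair the error made by the other. This last step resembles Erd\H{o}s's decomposition of a real number as a sum of two Liouville numbers (\cite{Er62}).

\renewcommand{\thetheorem}{\arabic{theorem}}
\numberwithin{theorem}{section}

\section{Preliminaries}

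A \emph{tracial} von Neumann algebra is one with a specified faithful normal tracial state $\tau$. Inclusions of von Neumann algebras are unital and trace preserving, and $E_Q$ is the trace preserving conditional expectation onto $Q$. A \emph{symmetry} is a self-adjoint unitary. A self-adjoint element is \emph{diffuse} if its spectral measure has no atoms.

\subsection{Derivations and rank}

Let $M$ be a tracial von Neumann algebra. We make $\U(M)$ an $M$-bimodule by setting $x\cdot\xi\cdot y=(x\otimes y^{\op})\xi$. We shall also consider derivations $Q\to\U(M)$ defined on a von Neumann subalgebra $Q\subseteq M$. Their relation to the Betti number is as follows.

\begin{theorem}[{\cite[Section 3]{Th08}}]\label{thm:Thom}
For a tracial von Neumann algebra $M$, we have $\beta_1^{(2)}(M)=0$ if and only if every derivation $M\to\U(M)$ is inner.
\end{theorem}

The \emph{rank} $\rk(\xi)$ of $\xi\in\U(M)$ is the trace of its left support projection, which equals the trace of its right support projection. Rank is subadditive, it satisfies $\rk(\xi\xi')\leq\min\{\rk(\xi),\rk(\xi')\}$, and it vanishes only at $0$. The next lemma is known (see \cite{Th08,PV15}), and we include its short proof.

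\begin{lemma}\label{lem:rank}
Let $Q\subseteq M$ be a von Neumann subalgebra and let $\delta:Q\to\U(M)$ be a derivation.
\begin{enumerate}[(i)]
\item If $p\in Q$ is a projection and $g\in pQp$, then $\rk(\delta(g))\leq2\tau(p)$.
\item Let $e_1,\dots,e_n\in\ker\delta$ be projections of trace $1/n$ with sum $1$. If $u\in Q$ commutes with them, then $\rk(\delta(u))\leq1/n$.
\item Let $a\in Q$ be self-adjoint and diffuse. Then $\delta$ agrees at $a$ with an inner derivation. If $\delta(a)=0$, then $\delta$ vanishes on every element that commutes with $a$. If $\delta(a)=0$ and $\delta$ is inner, then $\delta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the identity $g=pg$ gives $\delta(g)=(p\otimes1)\delta(g)+(1\otimes g^{\op})\delta(p)$. Each summand has rank at most $\tau(p)$.

For (ii), we have $e_i\cdot\delta(u)=\delta(u)\cdot e_i$ for all $i$. Hence $\delta(u)=(\sum_ie_i\otimes e_i^{\op})\delta(u)$, and the projection in brackets has trace $1/n$.

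For (iii), let $\mu$ be the spectral measure of $a$ and put $T=a\otimes1-1\otimes a^{\op}$. The kernel projection of $T$ has trace equal to the $\mu\times\mu$-measure of the diagonal, which is zero. So $T$ is invertible in $\U(M)$, and $T^{-1}\delta(a)$ implements the required inner derivation. Now suppose $\delta(a)=0$. If $x$ commutes with $a$, then $T\delta(x)=\delta(ax-xa)=0$, so $\delta(x)=0$. If $\delta$ is implemented by $\xi$, then $T\xi=0$, so $\xi=0$.
\end{proof}

\subsection{Moving errors into a corner}

The following elementary observation converts $2$-norm errors into errors that a derivation can tolerate.

\begin{lemma}\label{lem:corner}
Let $Q$ be a tracial von Neumann algebra and let $\kappa,\eta>0$. If $d\in Q$ satisfies $\|d\|_2^2\leq\kappa^2\eta/2$, then $d=r+g$, where $\|r\|\leq\kappa$ and $g\in pQp$ for a projection $p$ with $\tau(p)\leq\eta$. If $d$ is self-adjoint, then $r$ and $g$ can be taken self-adjoint.
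\end{lemma}
\begin{proof}
The projection $e=\chi_{(\kappa,\infty)}(|d|)$ has trace at most $\eta/2$. Put $r=d(1-e)$ and $g=de$. Let $p$ be the supremum of $e$ and the left support of $g$.
\end{proof}

\subsection{Central towers}

We use property $\Gamma$ in the following form, which is close to a construction of Christensen, Pop, Sinclair and Smith (\cite{CPSS03}).

\begin{definition}\label{def:tower}
A \emph{tower} in a tracial von Neumann algebra $Q$ is a sequence of mutually commuting unital copies of $M_2(\C)$, together with anticommuting symmetries $c_n,f_n$ generating the $n$-th copy. We put
\begin{equation}
D_k=\{c_n:n>k\}'\cap Q\qquad\text{and}\qquad D=\bigcup_{k}D_k.
\end{equation}
The tower is \emph{central} if $D$ is $\|\cdot\|_2$-dense in $Q$.
\end{definition}

Only the $c_n$ are required to be asymptotically central, and nothing of this kind is asked of the $f_n$. Every subsequence of a central tower is a central tower.

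For a finite set $I\subseteq\N$, let $R_I$ be the matrix algebra generated by the copies indexed by $I$. Let $C_I\subseteq R_I$ be the maximal abelian subalgebra generated by $\{c_n:n\in I\}$. We write $[k]=\{1,\dots,k\}$ and $R_0=\bigcup_kR_{[k]}$, and we let $R$ be the weak closure of $R_0$, a hyperfinite II$_1$ factor. Note that $R_{[k]}\subseteq D_k$, so $R_0$ is contained in the $^*$-algebra $D$.

If $I$ and $J$ are disjoint sets of the same finite size, the tensor flip is implemented by a symmetry $s\in R_{I\cup J}$ with $sR_Is=R_J$ and $sC_Is=C_J$. We call $s$ a \emph{flip} of $I$ and $J$.

\begin{lemma}\label{lem:tower}
A II$_1$ factor $M$ with property $\Gamma$ and separable predual has a central tower.
\end{lemma}
\begin{proof}
By Dixmier's theorem (\cite{Di69}), $M$ has a central sequence $(p_i)$ of projections of trace $1/2$. Let $(x_m)$ be $\|\cdot\|_2$-dense in the unit ball of $M$. Suppose that the first $k\geq0$ copies of $M_2(\C)$ have been chosen, and let $P$ be their relative commutant, a II$_1$ factor.

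Since $E_P$ is the average over a finite group of unitaries, $\|p_i-E_P(p_i)\|_2\to0$. Cut $E_P(p_i)$ at the spectral value $1/2$ and correct the trace inside $P$. This gives projections $p_i'\in P$ of trace $1/2$ with $\|p_i-p_i'\|_2\to0$. For large $i$, the symmetry $c_{k+1}=2p_i'-1$ satisfies $\|[c_{k+1},x_m]\|_2\leq2^{-k}$ for all $m\leq k$. Let $f_{k+1}\in P$ be a symmetry exchanging $p_i'$ and $1-p_i'$.

The expectation $E_{D_k}$ is the pointwise $\|\cdot\|_2$-limit of the finite products of the commuting expectations $x\mapsto\frac12(x+c_nxc_n)$, for $n>k$. Hence
\[
\|x_m-E_{D_k}(x_m)\|_2\leq\sum_{n>k}\|[c_n,x_m]\|_2,
\]
which tends to zero as $k\to\infty$.
\end{proof}

\subsection{Thin subalgebras}\label{subsec:thin}

This subsection is needed only for Theorem~\ref{thm:B}. Let $N$ be the II$_1$ factor $L(\mathrm{SL}_3(\Z))$, and fix a sequence $(w_n)$ of distinct group unitaries in $N$. Given a tracial von Neumann algebra $M\supseteq N$, we call a von Neumann subalgebra $Q\subseteq M$ \emph{thin} in $M$ if
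\begin{equation}\label{eq:thin}
\lim_{n\to\infty}\|E_Q(aw_nb)\|_2=0,\qquad a,b\in M.
\end{equation}
This is Popa's criterion for $N$ not to embed into $Q$ inside $M$ (\cite{Po06}), with the sequence of unitaries fixed in advance.

The scalars are thin because $w_n\to0$ weakly, and subalgebras of thin algebras are thin. It suffices to check \eqref{eq:thin} for $a$ and $b$ in spanning sets of a weakly dense $^*$-subalgebra. In particular, thinness passes to inductive limits of the ambient algebra. So does the condition $N'\cap M=\C$, as one sees by applying conditional expectations.

The next lemma is a form of \cite[Theorem 1.1]{IPP08}.

\begin{lemma}\label{lem:thin}
Let $M\supseteq N$ be tracial and let $B\subseteq M$ be thin. Let $P\supseteq B$ be tracial, and put $\widetilde M=M*_BP$.
\begin{enumerate}[(i)]
\item We have $N'\cap\widetilde M=N'\cap M$.
\item Every thin subalgebra of $M$ is thin in $\widetilde M$.
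\item If $B=\C$ and $Q$ is thin in $M$, then $W^*(Q,P)$ is thin in $\widetilde M$.
\item If $P=B\otimes M_2(\C)$, then $P$ is thin in $\widetilde M$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $^*$-algebra generated by $M$ and $P$ is spanned by the elements $a=a'a_0$, where $a_0\in M$ and $a'$ is either $1$ or a reduced word whose last letter lies in $P\ominus B$. It is also spanned by the adjoints of such elements, which we write as $b=b_0b'$. We claim that
\begin{equation}\label{eq:mixing}
\|E_M(aw_nb)-E_M(a)w_nE_M(b)\|_2\to0,\qquad a,b\in\widetilde M.
\end{equation}
It suffices to consider $a=a'a_0$ and $b=b_0b'$. If $a'=1$ or $b'=1$, the difference is zero. Otherwise $E_M(a)=0$, and $E_M(a'mb')=E_M(a'E_B(m)b')$ for all $m\in M$. Taking $m=a_0w_nb_0$ and using that $B$ is thin proves the claim.

Part (ii) is immediate from \eqref{eq:mixing}. For (i), let $x\in N'\cap\widetilde M$ and put $y=x-E_M(x)$, which also commutes with $N$. Then $\|E_M(y^*y)\|_2=\|E_M(y^*w_ny)\|_2\to0$, so $y=0$.

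For (iii), put $\widetilde Q=W^*(Q,P)$. If $m\in M$ and $E_Q(m)=0$, then $a'mb'$ is a reduced word with a letter orthogonal to $Q$, so it is orthogonal to $\widetilde Q$. Hence
\[
\|E_{\widetilde Q}(aw_nb)\|_2\leq\|a'\|\,\|b'\|\,\|E_Q(a_0w_nb_0)\|_2\to0.
\]

For (iv), the algebra $B$ is thin in $\widetilde M$ by (ii). Moreover $E_P(x)=\sum_\sigma E_B(x\sigma)\sigma$, where $\sigma$ runs over the identity and the three Pauli matrices.
\end{proof}

\section{The main construction}

Throughout this section, $Q$ is a tracial von Neumann algebra with a central tower, and $q\in\N$ is fixed. The index $j$ runs over $1,\dots,q$. Tuples of elements of $Q$ carry the maximum of the operator norms.

\begin{definition}\label{def:block}
A \emph{block} $\bb$ consists of elements $u^l\in D$ and $v_j^l\in R_0$, for $l\in\{-1,0,1\}$ and $1\leq j\leq q$. Its \emph{values} are
\begin{equation}
t_j(\bb)=\sum_{l=-1}^{1}[u^l,v_j^l].
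\end{equation}
The block has \emph{level} $k\geq1$ if all the $u^l$ lie in $D_k$ and all the $v_j^l$ lie in $R_{[k]}$.
\end{definition}

The same three elements $u^l$ serve for all $q$ values. We now describe the directions in which these values can be changed independently of one another.

\begin{notation}\label{not:register}
A \emph{register} of level $k$ is a set $I\subseteq\N\setminus[k]$ of size $k+q2^k$. For each register we fix a partition $I=L\sqcup L'$ with $|L|=k$. We list the minimal projections of $C_L$ as $e_\sigma$, for $1\leq\sigma\leq2^k$. We label the elements of $L'$ by the pairs $(j,\sigma)$, and write $c_{j\sigma},f_{j\sigma}$ for the corresponding symmetries of the tower. Put
\begin{equation}
F_j^I=\sum_\sigma e_\sigma f_{j\sigma}\in R_I\qquad\text{and}\qquad N_I=D\cap C_I'.
\end{equation}
Each $F_j^I$ is a symmetry that normalises $C_I$, and hence normalises the algebra $N_I$. Thus $N_IF_j^I=F_j^IN_I$ is an $N_I$-bimodule.
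\end{notation}

\begin{lemma}\label{lem:block}
Let $\bb$ be a block of level $k$, let $I$ be a register of level $k$, and let $\eta>0$. There are a block $\bb'$ and a constant $\kappa>0$ with the following properties.
\begin{enumerate}[(i)]
\item We have $\|\bb'-\bb\|\leq\eta$. The $u$-entries of $\bb'$ are those of $\bb$, and its $v$-entries lie in $R_{[k]\cup I}$.
\item Given $d_j\in N_IF_j^I$ with $\|d_j\|\leq\kappa$, there is a block $\bb''$ with $\|\bb''-\bb'\|\leq\eta$ and $t_j(\bb'')=t_j(\bb')+d_j$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s$ be a flip of $[k]$ and $L$. For $\theta\in(0,\pi/2)$, put $W_l=\exp(il\theta s)$. Let $\bb'$ be obtained from $\bb$ by replacing each $v_j^l$ with $W_lv_j^lW_l^*$. We fix $\theta$ so small that (i) holds.

Set $\lambda_{\pm1}=1/(2\sin^2\theta)$ and $\lambda_0=-\cos^2\theta/\sin^2\theta$. Expanding $W_{\pm1}=\cos\theta\pm is\sin\theta$ gives
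\begin{equation}\label{eq:three}
\sum_{l=-1}^1\lambda_lW_l\,x\,W_l^*=sxs,\qquad x\in Q.
\end{equation}

Now let $d_j=y_jF_j^I$, where $y_j\in N_I$ and $\|y_j\|\leq\kappa$. Extend the $e_\sigma$ to a system of matrix units $(e_{\rho\sigma})$ for $R_L$, and put $y_{j\sigma}=\sum_\rho e_{\rho\sigma}y_je_{\sigma\rho}$. These elements lie in $D$, have norm at most $\kappa$, and commute with $R_L$ and with $C_{L'}$. Since $y_j$ commutes with $C_L$, we have $y_j=\sum_\sigma e_\sigma y_{j\sigma}$. Define
\begin{equation}
a=\frac1{2\eta}\sum_{j,\sigma}y_{j\sigma}f_{j\sigma}c_{j\sigma}\qquad\text{and}\qquad\Delta v_j=\eta\sum_\sigma e_\sigma c_{j\sigma}.
\end{equation}
Then $a\in D$ commutes with $R_L$, while $\Delta v_j\in C_I$ has norm $\eta$. The symmetry $c_{j\sigma}$ commutes with every summand of $a$ except the one indexed by $(j,\sigma)$, and $[f_{j\sigma}c_{j\sigma},c_{j\sigma}]=2f_{j\sigma}$. Therefore
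\begin{equation}\label{eq:filter}
[a,\Delta v_j]=\sum_\sigma e_\sigma y_{j\sigma}f_{j\sigma}=y_jF_j^I=d_j.
\end{equation}

Put $\Delta u^l=\lambda_lW_l(sas)W_l^*\in D$. Let $\bb''$ be obtained from $\bb'$ by adding $\Delta u^l$ to $u^l$, and adding $\Delta v_j$ to each of the three $v$-entries with index $j$.

Both kinds of cross term vanish. First, $sas$ commutes with $sR_Ls=R_{[k]}$, so $\Delta u^l$ commutes with $W_lv_j^lW_l^*$. Second, $u^l\in D_k$ commutes with $C_I$, and hence with $\Delta v_j$. By \eqref{eq:three} and \eqref{eq:filter},
\[
t_j(\bb'')-t_j(\bb')=\Big[\sum_l\Delta u^l,\Delta v_j\Big]=[a,\Delta v_j]=d_j.
\]
Finally, $\|\Delta u^l\|\leq q2^k\kappa/(2\eta\sin^2\theta)$. So (ii) holds with $\kappa=2\eta^2\sin^2\theta/(q2^k)$.
\end{proof}

The subspaces $N_IF_j^I$ are small, and the register must be chosen before the required change is known. To reach arbitrary changes, we multiply blocks on both sides by elements of $R_0$.

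\begin{definition}\label{def:config}
A \emph{configuration} $X$ consists of six blocks $\bb_{00}$, $\bb_{01}$, $\bb_{10}$, $\bb_{11}$, $\bb_2$, $\bb_3$ and elements $\alpha_j,\beta_j\in R_0$. Its \emph{value} $\Phi(X)\in Q^q$ is given by
\begin{equation}\label{eq:Phi}
\begin{split}
\Phi_j(X)={}&t_j(\bb_{00})+t_j(\bb_{01})\beta_j+\alpha_jt_j(\bb_{10})+\alpha_jt_j(\bb_{11})\beta_j\\
&+t_j(\bb_2)+t_j(\bb_3).
\end{split}
\end{equation}
\end{definition}

The map $\Phi$ is polynomial, and it is linear in the eighteen $u$-entries of $X$. In the next lemma it is essential that $\kappa$ does not depend on how far along the tower one must go to find symmetries $c_n$ commuting with $z$.

\begin{lemma}\label{lem:config}
Let $X$ be a configuration and let $\eta>0$. There are a constant $\kappa>0$ and a configuration $X'$, with the same $u$-entries as $X$ and with $\|X'-X\|\leq\eta$, such that the following holds. For every $z\in D^q$ with $\|z\|\leq\kappa$, there is a configuration $X''$ with
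\[
\|X''-X'\|\leq\eta\qquad\text{and}\qquad\Phi(X'')=\Phi(X')+z.
\]
\end{lemma}
\begin{proof}
Choose $k$ such that all six blocks have level $k$ and all $\alpha_j,\beta_j$ lie in $R_{[k]}$. Choose disjoint registers $I_1,I_2,I_3$ of level $k$, and abbreviate $N_{I_i}$ to $N_i$. Apply Lemma~\ref{lem:block} to the four blocks $\bb_{\mu\nu}$ with the register $I_1$, to $\bb_2$ with $I_2$, and to $\bb_3$ with $I_3$. Let $X'$ consist of the six new blocks and the old $\alpha_j,\beta_j$. Let $\kappa_0$ be the least of the six constants.

Choose $K\geq1$ bounding the norms of all $\alpha_j$, $\beta_j$ and $t_j(\bb'_{\mu\nu})$. Put
\begin{equation}\label{eq:constants}
\zeta=\min\Big\{1,\eta,\frac{\kappa_0}{3K^2}\Big\}\qquad\text{and}\qquad\kappa=\frac{\zeta^2\kappa_0}{K^2}.
\end{equation}

Let $z\in D^q$ with $\|z\|\leq\kappa$. There is a set $J$ of the same size as $I_1$, disjoint from $[k]\cup I_1\cup I_2\cup I_3$, such that $C_J$ commutes with every $z_j$. Let $s$ be a flip of $I_1$ and $J$.

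We now fix $j$ and omit it from the notation. Write $F_i=F_j^{I_i}$ and $T_{\mu\nu}=t_j(\bb'_{\mu\nu})$. By Lemma~\ref{lem:block}(i) and the disjointness of the registers,
\begin{equation}\label{eq:membership}
T_{\mu\nu}\in N_2\cap N_3\qquad\text{and}\qquad\alpha,\beta\in N_1\cap N_2\cap N_3.
\end{equation}
Define
\begin{equation}
\Delta\alpha=\zeta F_2s,\qquad\Delta\beta=\zeta F_1sF_3,\qquad a=\zeta^{-2}(sF_2zF_3s)F_1.
\end{equation}
The element $F_2zF_3$ commutes with $C_J$, so $sF_2zF_3s$ commutes with $C_{I_1}$. Hence $a\in N_1F_1$. Since $s$ and the $F_i$ are symmetries,
\begin{equation}\label{eq:target}
\Delta\alpha\,a\,\Delta\beta=z.
\end{equation}
The elements $\Delta\alpha$ and $\Delta\beta$ lie in $R_0$ and have norm $\zeta\leq\eta$. From the registers on which their factors act, we see that
\begin{equation}\label{eq:membership2}
\Delta\alpha\in N_2F_2\qquad\text{and}\qquad\Delta\beta\in N_2\cap N_3F_3.
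\end{equation}
Put $\alpha''=\alpha+\Delta\alpha$ and $\beta''=\beta+\Delta\beta$. We shall change the values of the six blocks by
\begin{equation}\label{eq:changes}
\begin{gathered}
d_{00}=\alpha a\beta,\qquad d_{01}=-\alpha a,\qquad d_{10}=-a\beta,\qquad d_{11}=a,\\
d_2=-\Delta\alpha\,(T_{10}+T_{11}\beta''),\qquad d_3=-(T_{01}+\alpha T_{11})\,\Delta\beta.
\end{gathered}
\end{equation}
By \eqref{eq:membership} and \eqref{eq:membership2}, we have $d_{\mu\nu}\in N_1F_1$, $d_2\in N_2F_2$ and $d_3\in N_3F_3$. By \eqref{eq:constants},
\[
\|d_{\mu\nu}\|\leq K^2\zeta^{-2}\kappa=\kappa_0\qquad\text{and}\qquad\|d_2\|,\|d_3\|\leq3K^2\zeta\leq\kappa_0.
\]
So Lemma~\ref{lem:block}(ii) provides six blocks that realise the changes \eqref{eq:changes} for all $j$ at once. Together with the $\alpha_j''$ and $\beta_j''$, they form a configuration $X''$ with $\|X''-X'\|\leq\eta$.

It remains to compute the change in \eqref{eq:Phi}. Replacing $\alpha,\beta$ by $\alpha'',\beta''$, with the $T_{\mu\nu}$ unchanged, adds
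\[
\Delta\alpha\,(T_{10}+T_{11}\beta'')+(T_{01}+\alpha T_{11})\,\Delta\beta.
\]
This is cancelled by $d_2+d_3$. The changes to the first four blocks then add
\[
d_{00}+d_{01}\beta''+\alpha''d_{10}+\alpha''d_{11}\beta''=(\alpha''-\alpha)\,a\,(\beta''-\beta),
\]
which equals $z$ by \eqref{eq:target}.
\end{proof}

We now iterate Lemma~\ref{lem:config}. The elements to be represented can be approximated from $D$ only in the $2$-norm, and we collect the resulting errors in a single corner.

\begin{theorem}\label{thm:compression}
Let $Q$ be a tracial von Neumann algebra with a central tower, and let $R$ be the von Neumann algebra generated by the tower. Let $x_1,\dots,x_q\in Q$ and $\eps>0$. Then there are $u_1,\dots,u_{72}\in Q$, elements $a_{jl},b_{jl}\in R$, and a projection $p\in Q$ with $\tau(p)\leq\eps$, such that
\begin{equation}\label{eq:compression}
x_j-\sum_{l=1}^{72}a_{jl}u_lb_{jl}\in pQp,\qquad j=1,\dots,q.
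\end{equation}
\end{theorem}
\begin{proof}
Let $X_0$ and $X_1$ be the zero configuration. Apply Lemma~\ref{lem:config} to $X_0$, with $\eta=1$, to get $X_0'$ and $\kappa_0\leq1$. The $u$-entries of $X_0'$ vanish, so $\Phi(X_0')=0$. The conclusion is unaffected by rescaling $x=(x_1,\dots,x_q)$, so we may assume that $\|x\|\leq\kappa_0/2$.

We construct configurations $X_m,X_m'$, constants $\kappa_m\leq2^{-m}$, and an increasing sequence of projections $p_m$ with $\tau(p_m)\leq(1-2^{-m})\eps$. The pair $(X_m',\kappa_m)$ will come from applying Lemma~\ref{lem:config} to $X_m$ with some $\eta\leq2^{-m}$, and we shall have
\begin{equation}\label{eq:invariant}
x-\Phi(X_m')-\Phi(X_{m+1})=r_m+g_m,
\end{equation}
where $\|r_m\|\leq\kappa_m/2$ and $g_m\in(p_mQp_m)^q$. For $m=0$, take $r_0=x$, $g_0=0$ and $p_0=0$.

Suppose that \eqref{eq:invariant} holds for $m$. Apply Lemma~\ref{lem:config} to $X_{m+1}$ to get $X_{m+1}'$ and $\kappa_{m+1}\leq2^{-m-1}$. By continuity of $\Phi$, we can take $\eta\leq2^{-m-1}$ so small that $\|\Phi(X_{m+1}')-\Phi(X_{m+1})\|\leq\kappa_m/2$. Then
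\[
x-\Phi(X_m')-\Phi(X_{m+1}')=r+g_m
\]
for some $r\in Q^q$ with $\|r\|\leq\kappa_m$.

Let $z\in D^q$ be obtained by applying $E_{D_k}$ to the entries of $r$. Then $\|z\|\leq\kappa_m$, and the entries of $r-z$ tend to zero in the $2$-norm as $k\to\infty$. For large $k$, Lemma~\ref{lem:corner}, applied to each entry, gives
\[
r-z=r_{m+1}+g,\qquad\|r_{m+1}\|\leq\kappa_{m+1}/2,\qquad g\in(eQe)^q,
\]
where $e$ is a projection of trace at most $2^{-m-1}\eps$. By the defining property of $X_m'$, there is a configuration $X_{m+2}$ with $\|X_{m+2}-X_m'\|\leq2^{-m}$ and $\Phi(X_{m+2})=\Phi(X_m')+z$. Now \eqref{eq:invariant} holds for $m+1$, with $g_{m+1}=g_m+g$ and $p_{m+1}=p_m\vee e$.

We have $\|X_{m+2}-X_m\|\leq2^{1-m}$. So the even and the odd subsequences of $(X_m)$ converge in norm, to tuples $Y$ and $Y'$ respectively. Their $u$-entries lie in $Q$ and their other entries lie in $R$. We evaluate $\Phi$ on them by the same polynomial formula. Since $\|X_m'-X_m\|\to0$ and $r_m\to0$, it follows from \eqref{eq:invariant} that $g_m$ converges in norm to $x-\Phi(Y)-\Phi(Y')$.

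Put $p=\bigvee_mp_m$. Then $\tau(p)\leq\eps$, and the limit lies in the closed set $(pQp)^q$. Finally, $Y$ and $Y'$ have thirty-six $u$-entries between them. Each contributes two terms of the form $aub$, with $a,b\in R$, to $\Phi_j(Y)+\Phi_j(Y')$. Listing each entry twice gives \eqref{eq:compression}.
\end{proof}

Theorem~\ref{thm:C} follows from Theorem~\ref{thm:compression} and Lemma~\ref{lem:tower}.

\section{The main theorems}

We first apply Theorem~\ref{thm:compression} to derivations. The algebra with a central tower is allowed to be a proper subalgebra, and need not be a factor. Both freedoms will be used for Theorem~\ref{thm:B}.

\begin{proposition}\label{prop:inner}
Let $M$ be a tracial von Neumann algebra and let $Q\subseteq M$ be a von Neumann subalgebra with a central tower. Then every derivation $\delta:Q\to\U(M)$ is inner.
\end{proposition}
\begin{proof}
The element $a=\sum_n2^{-n}c_{2n}$ is uniformly distributed on $[-1,1]$. By Lemma~\ref{lem:rank}(iii), we may subtract an inner derivation and assume that $\delta(a)=0$. We shall show that $\delta=0$.

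Replace the tower by the subsequence of its odd terms. This is again a central tower, and the von Neumann algebra $R$ that it generates commutes with $a$. By Lemma~\ref{lem:rank}(iii), $\delta$ vanishes on $R$. It is therefore an $R$-bimodule map.

Fix $x\in Q$, $k\in\N$ and $\eps>0$. Put $n=2^k$, let $(e_{\rho\sigma})$ be matrix units for $R_{[k]}$, and let $P=R_{[k]}'\cap Q$. For $m\geq k$, the expectation $E_{D_m}$ is $R_{[k]}$-bimodular, so it maps $P$ into $P$. Hence the terms of the tower after the $k$-th form a central tower in $P$.

Write $x=\sum_{\rho,\sigma}e_{\rho\sigma}x_{\rho\sigma}$ with $x_{\rho\sigma}\in P$. Apply Theorem~\ref{thm:compression} in $P$ to these $n^2$ elements. We get
\[
x_{\rho\sigma}=\sum_{l=1}^{72}a_{\rho\sigma l}\,u_l\,b_{\rho\sigma l}+g_{\rho\sigma},
\]
where $u_l\in P$, the coefficients lie in $R$, and $g_{\rho\sigma}\in pPp$ for a projection $p$ with $\tau(p)\leq\eps$. Thus
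\begin{equation}
\delta(x)=\sum_{l=1}^{72}\Big(\sum_{\rho,\sigma}e_{\rho\sigma}a_{\rho\sigma l}\otimes b_{\rho\sigma l}^{\op}\Big)\delta(u_l)+\sum_{\rho,\sigma}(e_{\rho\sigma}\otimes1)\delta(g_{\rho\sigma}).
\end{equation}
Each $u_l$ commutes with the $n$ projections $e_{\sigma\sigma}$. Parts (i) and (ii) of Lemma~\ref{lem:rank} now give
\[
\rk(\delta(x))\leq\frac{72}{n}+2n^2\eps.
\]
Letting first $\eps\to0$ and then $k\to\infty$, we obtain $\delta(x)=0$.
\end{proof}

\begin{theorem}[Theorem~\ref{thm:A}]
Let $M$ be a II$_1$ factor with property $\Gamma$. Then every derivation $M\to\U(M)$ is inner, and $\beta_1^{(2)}(M)=0$.
\end{theorem}
\begin{proof}
Let $\delta$ be a derivation and fix a diffuse self-adjoint element $a\in M$. By Lemma~\ref{lem:rank}(iii), we may assume that $\delta(a)=0$.

Let $x\in M$. Every finite subset of a factor with property $\Gamma$ lies in a subfactor with property $\Gamma$ and separable predual; see \cite[Section 7]{CPSS03}. Let $Q$ be such a subfactor containing $a$ and $x$. By Lemma~\ref{lem:tower} and Proposition~\ref{prop:inner}, the restriction $\delta|_Q$ is inner. It vanishes at $a$, so it is zero by Lemma~\ref{lem:rank}(iii). Hence $\delta(x)=0$. The statement about $\beta_1^{(2)}(M)$ follows from Theorem~\ref{thm:Thom}.
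\end{proof}

We turn to full factors. We shall arrange that, outside a small corner, every self-adjoint element is a polynomial in elements of ten subalgebras with central towers. These subalgebras depend on the element, but they all contain one fixed diffuse algebra.

\begin{theorem}[Theorem~\ref{thm:B}]
Every tracial von Neumann algebra $P$ with separable predual embeds into a full II$_1$ factor $M$ with separable predual such that $\beta_1^{(2)}(M)=0$.
\end{theorem}
\begin{proof}
We use the notation of Section~\ref{subsec:thin}.

\smallskip\noindent\emph{Step 1: construction of $M$.} We build increasing sequences $(M_n)$, $(\cD_n)$ and $(\cQ_n)$ with the following properties.
\begin{enumerate}[(a)]
\item $M_n\supseteq N$ is a tracial von Neumann algebra with separable predual, and $N'\cap M_n=\C$.
\item $\cD_n\subseteq M_n$ is a countable unital $^*$-subalgebra over $\mathbb Q(i)$. Its unit ball is $\|\cdot\|_2$-dense in that of $M_n$, and it contains $(1-h^2)^{1/2}$ whenever it contains a self-adjoint contraction $h$.
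\item $\cQ_n$ is a countable set of thin subalgebras of $M_n$.
\end{enumerate}
Any countable subset of $M_n$ can be enlarged to an algebra as in (b).

Put $A=L^\infty[0,1]$, $M_0=N*(P\ovt A)$ and $\cQ_0=\{A\}$, and choose any $\cD_0$. Conditions (a) and (c) follow from parts (i) and (iii) of Lemma~\ref{lem:thin}, with $B=\C$.

Given the $n$-th stage, form $M_n*L(\Z)$ and let $\gamma_n$ be the Haar unitary generating $L(\Z)$. Let $G_n$ be the countable set of unitaries $v\gamma_n^{\pm1}v'$, where $v$ and $v'$ are unitaries in $\cD_n$. Each $\gamma\in G_n$ is again a Haar unitary that is free from $M_n$ and generates $M_n*L(\Z)$ together with $M_n$. By Lemma~\ref{lem:thin}(iii), the algebra $W^*(Q,\gamma)$ is thin for all $Q\in\cQ_n$ and $\gamma\in G_n$.

Enumerate the pairs $(Q,\gamma)$. For each in turn, put $B=W^*(Q,\gamma)$ and replace the ambient algebra by its amalgamated free product with $B\otimes M_2(\C)$ over $B$. Write $Q[\gamma]$ for this copy of $B\otimes M_2(\C)$. By Lemma~\ref{lem:thin}, at every step the relative commutant of $N$ stays trivial, thin subalgebras stay thin, and $Q[\gamma]$ is thin.

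Let $M_{n+1}$ be the inductive limit of these algebras. Let $\cQ_{n+1}$ consist of $\cQ_n$ and all the algebras $Q[\gamma]$, and choose $\cD_{n+1}$ containing $\cD_n\cup\{\gamma_n\}$. Finally, let $M$ be the tracial inductive limit of the $M_n$, and put $\cD=\bigcup_n\cD_n$ and $\cQ=\bigcup_n\cQ_n$.

\smallskip\noindent\emph{Step 2: $M$ is a full II$_1$ factor.} We have $N'\cap M=\C$, so $M$ is a II$_1$ factor. The group $\mathrm{SL}_3(\Z)$ acts on $L^2(M)\ominus\C$ by conjugation, with no non-zero invariant vector. It has property (T) (see \cite{BHV08}), so there are no almost invariant unit vectors. Hence $M$ does not have property $\Gamma$.

\smallskip\noindent\emph{Step 3: a formula for the elements of $M$.} For $t\in M^{10}$, put
\[
\Psi(t)=\re(t_1t_2+t_3+\dots+t_{10}).
\]
Let $x\in M$ be self-adjoint with $\|x\|\leq1/4$, and let $\eps>0$. Put $\theta_m=2^{-m-1}$ for $m\geq0$. We construct $t^{(m)}\in\cD^{10}$, algebras $Q_i^{(m)}\in\cQ$ containing $t_i^{(m)}$, and increasing projections $p_m$ with $\tau(p_m)\leq(1-2^{-m})\eps$. They will satisfy $\|t^{(m+1)}-t^{(m)}\|\leq\theta_m$ and
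\begin{equation}\label{eq:invariantB}
x-\Psi(t^{(m)})=r_m+g_m,
\end{equation}
where $r_m$ is self-adjoint, $\|r_m\|\leq\theta_m^2$ and $g_m\in p_mMp_m$. We start with $t^{(0)}=0$, $Q_i^{(0)}=A$, $r_0=x$, $g_0=0$ and $p_0=0$.

Suppose that the $m$-th stage has been reached. By (b) and Lemma~\ref{lem:corner}, we can write $r_m=\theta_m^2h+r_{m+1}+g$ with all three terms self-adjoint. Here $h\in\cD$ is a contraction, $\|r_{m+1}\|\leq\theta_{m+1}^2$, and $g\in eMe$ for a projection $e$ of trace at most $2^{-m-1}\eps$.

Choose $n$ such that $\cD_n$ contains $h$ and all the $t_i^{(m)}$, and $\cQ_n$ contains all the $Q_i^{(m)}$. The unitary $u=h+i(1-h^2)^{1/2}$ lies in $\cD_n$ and has real part $h$. The elements $t_1^{(m)}$ and $t_2^{(m)}$ are contractions, because $\sum_m\theta_m=1$. Applying the same formula to their real and imaginary parts, we can write
\[
t_1^{(m)}=\tfrac12(v_1+\dots+v_4)\qquad\text{and}\qquad t_2^{(m)}=\tfrac12(v_1'+\dots+v_4'),
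\]
where the $v_l$ and $v_l'$ are unitaries in $\cD_n$. Put $t^{(m+1)}=t^{(m)}+\Delta$, where
\begin{equation}
\begin{aligned}
\Delta_1&=\theta_mu\gamma_n,&\Delta_{2+l}&=-\tfrac12\theta_mu\gamma_nv_l',\\
\Delta_2&=\theta_m\gamma_n^*,&\Delta_{6+l}&=-\tfrac12\theta_mv_l\gamma_n^*,
\end{aligned}
\qquad l=1,\dots,4.
\end{equation}
The last eight increments cancel $\Delta_1t_2^{(m)}+t_1^{(m)}\Delta_2$, while $\Delta_1\Delta_2=\theta_m^2u$. Therefore $\Psi(t^{(m+1)})=\Psi(t^{(m)})+\theta_m^2h$. So \eqref{eq:invariantB} holds for $m+1$, with $g_{m+1}=g_m+g$ and $p_{m+1}=p_m\vee e$. Each $\Delta_i$ is a scalar multiple of some $\gamma^{(i)}\in G_n$, and we put $Q_i^{(m+1)}=Q_i^{(m)}[\gamma^{(i)}]$.

The sequence $(t^{(m)})$ converges in norm to some $t\in M^{10}$. As in the proof of Theorem~\ref{thm:compression}, we obtain
\begin{equation}\label{eq:finalB}
x-\Psi(t)\in pMp,\qquad\text{where }p=\bigvee_mp_m\text{ has trace at most }\eps.
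\end{equation}

Let $Q_i$ be the von Neumann algebra generated by the increasing sequence $(Q_i^{(m)})_m$. It contains $A$ and $t_i$. The copy of $M_2(\C)$ adjoined in forming $Q_i^{(m+1)}$ commutes with $Q_i^{(m)}$, which contains all the earlier copies. So these copies form a tower in $Q_i$. It is central, because the associated algebra $D$ contains every $Q_i^{(m)}$.

\smallskip\noindent\emph{Step 4: derivations are inner.} Let $\delta:M\to\U(M)$ be a derivation, and fix a diffuse self-adjoint element $a\in A$. We may assume that $\delta(a)=0$. Take $x$ and $\eps$ as in Step 3. By Proposition~\ref{prop:inner}, the restriction of $\delta$ to each $Q_i$ is inner. As $a\in Q_i$, this restriction is zero by Lemma~\ref{lem:rank}(iii). In particular, $\delta$ vanishes on all $t_i$ and $t_i^*$, and hence on $\Psi(t)$.

Now \eqref{eq:finalB} and Lemma~\ref{lem:rank}(i) give $\rk(\delta(x))\leq2\eps$. Since $\eps$ was arbitrary, $\delta(x)=0$. Such elements $x$ span $M$, so $\delta=0$. By Theorem~\ref{thm:Thom}, $\beta_1^{(2)}(M)=0$.
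\end{proof}

\begin{thebibliography}{99}

\bibitem{AK15} V.~Alekseev and D.~Kyed, \emph{Measure continuous derivations on von Neumann algebras and applications to $L^2$-cohomology}, J. Operator Theory \textbf{73} (2015), 91--111.

\bibitem{BHV08} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{CIKE23} I.~Chifan, A.~Ioana and S.~Kunnawalkam Elayavalli, \emph{An exotic II$_1$ factor without property Gamma}, Geom. Funct. Anal. \textbf{33} (2023), 1243--1265.

\bibitem{CPSS03} E.~Christensen, F.~Pop, A.~M.~Sinclair and R.~R.~Smith, \emph{Hochschild cohomology of factors with property $\Gamma$}, Ann. of Math. (2) \textbf{158} (2003), 635--659.

\bibitem{CS05} A.~Connes and D.~Shlyakhtenko, \emph{$L^2$-homology for von Neumann algebras}, J. Reine Angew. Math. \textbf{586} (2005), 125--168.

\bibitem{Di69} J.~Dixmier, \emph{Quelques propri\'et\'es des suites centrales dans les facteurs de type II$_1$}, Invent. Math. \textbf{7} (1969), 215--225.

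\bibitem{Er62} P.~Erd\H{o}s, \emph{Representations of real numbers as sums and products of Liouville numbers}, Michigan Math. J. \textbf{9} (1962), 59--60.

\bibitem{Ev24} S.~Evington, \emph{Traces on the uniform tracial completion of $\mathcal Z$-stable C$^*$-algebras}, arXiv preprint, July 2024.

\bibitem{HKSY26} J.~Huang, K.~Kudaybergenov, F.~Sukochev and B.~Yan, \emph{Derivations and the first $L^2$-cohomology of free group factors}, arXiv:2611.32121.

\bibitem{IPP08} A.~Ioana, J.~Peterson and S.~Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008), 85--153.

\bibitem{Po06} S.~Popa, \emph{Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. \textbf{165} (2006), 369--408.

\bibitem{PV15} S.~Popa and S.~Vaes, \emph{Vanishing of the first continuous $L^2$-cohomology for II$_1$ factors}, Int. Math. Res. Not. (2015), 3899--3907.

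\bibitem{Th08} A.~Thom, \emph{$L^2$-cohomology for von Neumann algebras}, Geom. Funct. Anal. \textbf{18} (2008), 251--270.

\bibitem{Vo96} D.~Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory III: the absence of Cartan subalgebras}, Geom. Funct. Anal. \textbf{6} (1996), 172--199.

\end{thebibliography}

\end{document}
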